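\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\om}{{\omega}}
\newcommand{\Om}{{\Omega}}
\newcommand{\Ham}{{\rm Ham}^c}
\newcommand{\THam}{\widetilde{\rm Ham}{}^c}
\newcommand{\Cal}{{\rm Cal}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\id}{{\rm id}}
\newcommand{\Ll}{{\mathcal L}}
\newcommand{\Tphi}{{\widetilde\phi}}
\newcommand{\Tpsi}{{\widetilde\psi}}
\newcommand{\less}{{\smallsetminus}}
\newcommand{\NI}{{\noindent}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Hamiltonian groups of finite Hofer diameter}
\author{Claude}
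\date{Autonomous unpublished manuscript}

\begin{abstract}
Sikorav showed that the Hamiltonian diffeomorphisms of $\R^{2n}$ with support in a fixed ball form a bounded set in Hofer's metric. The full Hamiltonian group of a symplectic manifold has been expected to be unbounded. We show that for noncompact manifolds this is false. In each dimension $2n\ge4$ we construct a symplectic manifold, containing $\R^{2n}$ as an open subset, on which Hofer's metric is nondegenerate and has finite diameter. It follows that the energy--capacity inequality and the nonsqueezing theorem, which are usually quoted for arbitrary symplectic manifolds, need a hypothesis at infinity. We also give an example of finite homotopy type, and an example of finite volume in which the Hamiltonian group has diameter zero although its universal cover has infinite diameter. The upper bounds are elementary; holomorphic curves are used only to prove nondegeneracy.
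\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Let $(M,\om)$ be a connected symplectic manifold without boundary. We write $\Ham(M)$ for the group of time $1$ maps of compactly supported Hamiltonians $H:M\times[0,1]\to\R$, and $\THam(M)$ for its universal cover. The length of $H$ is
$$
\Ll(H):=\int_0^1\bigl(\max H_t-\min H_t\bigr)\,dt,
$$
and the Hofer pseudonorm $\|\cdot\|$ of an element of either group is the infimum of the lengths of the Hamiltonians that generate it \cite{H}. Its supremum over the group is the {\it Hofer diameter}. The {\it displacement energy} of a compact set $K\subset M$ is
$$
e(K):=\inf\bigl\{\|\psi\|\ :\ \psi\in\Ham(M),\ \psi(K)\cap K=\emptyset\bigr\}.
$$

One of the oldest problems about this geometry is whether the diameter is always infinite. The expected answer is yes; see McDuff \cite{Mcm,Mcs}. For closed $M$, Ostrover \cite{Os} proved this for the universal cover. Schwarz \cite{Sch} and McDuff \cite{Mcm} found conditions under which the (asymptotic) spectral invariants have no monodromy, and then the result descends to the group itself.

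For noncompact $M$ there are two standard arguments. If $M$ has finite volume, the Calabi homomorphism
$$
\Cal:\THam(M)\to\R,\qquad \Cal(\Tphi_H):=\int_0^1\!\!\int_M H_t\,\frac{\om^n}{n!}\,dt,
$$
gives a lower bound for the pseudonorm \cite{LM2}, though it need not vanish on loops \cite{Mcs}. If the volume is infinite this bound disappears, and McDuff suggests in \cite{Mcs} that one look for a version of the energy--capacity inequality instead. This works for $\R^{2n}$, where it is expensive to displace a large ball.

Our main result is that the diameter can be finite, even in the presence of arbitrarily large displaceable balls.

\begin{thm}\label{thm:main}
There is a simply connected symplectic $4$-manifold $M$, containing the standard $\R^4$ as an open subset, such that:\smallskip

\NI{\rm (i)} $\|\Tphi\|\le384$ for all $\Tphi\in\THam(M)$;\smallskip

\NI{\rm (ii)} $\|\phi\|>0$ for all $\phi\ne\id$ in $\Ham(M)$.\smallskip

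\NI Both statements also hold for $M\times N$, where $N$ is $\R^{2k}$ or any closed symplectic manifold. Thus in every even dimension $\ge4$ there is a manifold on which Hofer's metric is a genuine metric of finite diameter.
\end{thm}

The manifold $M$ is a staircase. It has a Hamiltonian circle action whose moment map $r$ has a local minimum, along a strip of infinite area, at each integer level. A compact set lying between two nearby levels of $r$ can be slid sideways onto one of these steps, where it is cheap to displace. A long translation is then assembled from three commuting flows, each of which is supported in a disjoint union of such layers.

Denote by $D(a)\subset\C$ the open disc of area $a$.

\begin{cor}\label{cor:sq}
Let $M$ be the manifold of Theorem~\ref{thm:main}.\smallskip

\NI{\rm (i)} $M$ contains symplectic balls of every capacity, and $e(K)\le96$ for every compact $K\subset M$.\smallskip

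\NI{\rm (ii)} Every standard $6$-ball embeds symplectically in $M\times D(801)$.
\end{cor}

\begin{rmk}\label{rmk:main}
(i) The energy--capacity inequality, the nonsqueezing theorem for $M\times D(a)$ and the nondegeneracy of Hofer's pseudonorm are stated by Lalonde--McDuff \cite{LM1} for arbitrary symplectic manifolds. Corollary~\ref{cor:sq} contradicts the first two statements in that generality, and Theorem~\ref{thm:vol} below contradicts the third. This is why we prove Theorem~\ref{thm:main}(ii) directly. We do not attempt to locate the step in \cite{LM1} at which a condition at infinity is needed. The cases of $\R^{2n}$ and of closed manifolds are not affected, and have independent proofs; see \cite{Gr,H,U}.\smallskip

\NI(ii) Our methods do not decide the diameter question for closed manifolds. Indeed, by Usher's energy--capacity inequality \cite{U} and Corollary~\ref{cor:sq}(i), large precompact open subsets of $M$ embed in no closed symplectic $4$-manifold. The mechanism is also absent there: on a closed connected manifold the moment map of a circle action has only one local minimum value \cite{At}.\smallskip

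\NI(iii) There is no noncompact example of dimension $2$. If the area is finite then $\Cal$ descends to $\Ham$, because $\om$ is exact. If it is infinite then there are arbitrarily large displaceable discs, and the energy--capacity inequality holds because every compact subsurface lies in a closed surface.
\end{rmk}

The staircase has infinitely many steps, but two suffice if one does not ask for large balls.

\begin{prop}\label{prop:two}
There is a symplectic $4$-manifold $M'$, homotopy equivalent to a wedge of three $2$-spheres, such that $\|\cdot\|$ is nondegenerate on $\Ham(M')$ and is at most $288$ on $\THam(M')$.
\end{prop}

These examples have infinite volume. In finite volume $\THam$ always has infinite diameter, and so, as in \cite{Mcm}, the issue is what survives on passing to $\Ham$. It can happen that nothing does.

\begin{thm}\label{thm:vol}
There is a connected noncompact symplectic $4$-manifold $Z$ of finite volume such that
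$$
\|\Tphi\|=|\Cal(\Tphi)|/\Vol(Z)\quad\mbox{ for all }\ \Tphi\in\THam(Z),
$$
and $\Cal\bigl(\pi_1(\Ham(Z))\bigr)$ is dense in $\R$. Hence $\|\cdot\|$ vanishes identically on $\Ham(Z)$.
\end{thm}

\begin{rmk}
(i) McDuff shows in \cite{Mcm} that if $U$ is a precompact open subset of an arbitrary noncompact symplectic manifold, then the area pseudonorm, and hence also Hofer's, is nondegenerate on $\Ham(U)$. She points out that the pseudonorms might depend on $U$. By Theorem~\ref{thm:vol} they can even decrease to zero as $U$ exhausts the manifold.\smallskip

\NI(ii) The closest earlier result seems to be Sikorav's observation, recorded in \cite{Ch2}, that the Lagrangian sphere in Muller's exotic $\R^6$ \cite{Mu} has zero displacement energy. That concerns a Lagrangian rather than an open set, and its proof uses a Liouville flow.

The algebraic tools in \S\ref{ss:comm} are due to Sikorav \cite{Si1} and Eliashberg--Polterovich \cite{ElP}. The idea of cutting a Hamiltonian into commuting pieces with displaceable supports comes from Entov--Polterovich \cite{EP}, and that of displacing a level set by means of a nearby minimum of the moment map from McDuff's probes \cite{Mcp}. The thin ladder in \S\ref{ss:vol} was suggested by Biran's Lagrangian barriers \cite{Bi}.\smallskip

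\NI(iii) We do not know whether the Hofer diameter can be finite for the interior of a compact symplectic manifold with boundary, or for an open subset of $\R^{2n}$.
\end{rmk}

\section{The Hofer pseudonorm}\label{s:hof}

This section collects the estimates that we need on a general noncompact manifold $M$. Our sign convention is $\om(X_H,\cdot)=-dH$. We write $\Tphi^t_H\in\THam(M)$ for the class of the flow of $H$ up to time $t$, and $\Tphi_H:=\Tphi^1_H$. The pseudonorm is symmetric, subadditive and conjugation invariant. Hence $d(a,b):=\|a^{-1}b\|$ is a bi-invariant pseudometric, and $\|[a,b]\|\le2\|b\|$, where $[a,b]:=aba^{-1}b^{-1}$. Further,
\begin{equation}\label{eq:lip}
d(\Tphi_H,\Tphi_G)\le\Ll(H-G).
\end{equation}
An element of $\THam(M)$ is said to be {\it supported in} a set if it is generated by a Hamiltonian with compact support in that set. Elements with disjoint supports commute.

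We shall use three simple facts about displacement energy. First, $e(\psi(K))=e(K)$ for $\psi\in\Ham(M)$, however large $\|\psi\|$ may be. Second, a closed round disc of area $a$ in $\C$ is displaced by the time $1$ map of a compactly supported function with values in $[0,2a]$; one cuts off an affine function, whose oscillation on the swept region need only exceed $4a/\pi$. Third, suppose that $G$ displaces the compact set $S\subset W$, and that $\chi:U\to[0,1]$ has compact support and equals $1$ near the compact set $K$. Then $\chi G$ displaces $K\times S$ in $U\times W$, and $\Ll(\chi G)\le\Ll(G)$ provided that each $G_t$ takes the value $0$.

\subsection{Commutators}\label{ss:comm}

The first lemma is taken from \cite{ElP}.

\begin{lemma}\label{le:comm}
If $a,b\in\THam(M)$ are supported in the compact set $K$, then $\|[a,b]\|\le4e(K)$.
\end{lemma}

\begin{proof}
Suppose that the endpoint of $\Tpsi$ displaces $K$. Then $c:=\Tpsi\, b^{-1}\Tpsi^{-1}$ commutes with $a$. Therefore $[a,b]=[a,bc]=[a,[b,\Tpsi]]$, which has pseudonorm at most $4\|\Tpsi\|$.
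\end{proof}

\begin{defn}
An open set $U\subset M$ is {\bf roomy} if for each compact $K\subset U$ and each $\ell\ge1$ there is $g\in\Ham(U)$ such that $K,g(K),\dots,g^\ell(K)$ are pairwise disjoint.
\end{defn}

No bound on $\|g\|$ is required here. The next lemma is Sikorav's trick; see \cite{Si1} and also \cite{BIP}.

\begin{lemma}\label{le:sik}
Suppose that $U\subset M$ is roomy, and that every compact subset of $U$ has displacement energy at most $\kappa$ in $M$. Then $\|\Tphi\|\le4\kappa$ for every $\Tphi\in\THam(M)$ that is supported in $U$.
\end{lemma}

\begin{proof}
Let $\Tphi=\Tphi_H$, where $H$ is supported in the compact set $K\subset U$. Given $\ell$, choose $g$ as in the definition, and use the same letter for a lift supported in $U$. Put $a_i:=\Tphi_H^{i/\ell}$, and write $a^{(i)}:=g^iag^{-i}$. Define
$$
b:=a_1^{(0)}a_2^{(1)}\cdots a_\ell^{(\ell-1)}.
$$
Since factors with different superscripts commute and $a_0=\id$, we have
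$$
[b^{-1},g]\;=\;b^{-1}\cdot gbg^{-1}\;=\;\Bigl(\prod_{i=0}^{\ell-1}\bigl(a_{i+1}^{-1}a_i\bigr)^{(i)}\Bigr)\,\Tphi^{(\ell)}.
$$
Each $a_{i+1}^{-1}a_i$ is generated by a Hamiltonian that is supported in $K$ and has absolute value at most $\max|H|/\ell$. The factors in the large bracket have disjoint supports, and so their product has pseudonorm at most $2\max|H|/\ell$. On the other hand, $b$ and $g$ are supported in a common compact subset of $U$. Hence Lemma~\ref{le:comm} gives
$$
\|\Tphi\|=\|\Tphi^{(\ell)}\|\le4\kappa+2\max|H|/\ell.
$$
Now let $\ell\to\infty$.
\end{proof}

\subsection{Degenerate pseudonorms}

The following result is needed only for Theorem~\ref{thm:vol}. It is close to the description of the $L^p$ pseudonorms in \cite{ElP}.

\begin{prop}\label{prop:null}
Let $M$ be connected and noncompact, and suppose that $e(B)=0$ for some compact set $B$ with nonempty interior. Then $\|\Tphi\|=|\Cal(\Tphi)|/\Vol(M)$ for all $\Tphi\in\THam(M)$.
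\end{prop}

\begin{proof}
Let $V$ be the set of all $H\in C^\infty_c(M)$ such that $\|\Tphi_H^t\|=0$ for every $t$. We claim that
\begin{equation}\label{eq:V}
d(\Tphi^t_{H+G},\Tphi^t_G)=0\quad\mbox{ for all }\ H\in V,\ G\in C_c^\infty(M).
\end{equation}
The path $\phi_H^s\phi_G^s$ is generated by $H+G\circ\phi_H^{-s}$. Hence, by (\ref{eq:lip}),
$$
d\bigl(\Tphi_{H+G}^{t/\ell},\Tphi_G^{t/\ell}\bigr)=d\bigl(\Tphi_{H+G}^{t/\ell},\Tphi_H^{t/\ell}\Tphi_G^{t/\ell}\bigr)=O(\ell^{-2}).
$$
The claim follows because $d(a^\ell,b^\ell)\le\ell\, d(a,b)$.

Thus $V$ is a vector space. It is invariant under $\Ham(M)$, and by (\ref{eq:lip}) it is closed in $C_c^\infty(M)$ under uniform convergence. Differentiating $H\circ\phi_G^t$, we find that $\{H,G\}\in V$ whenever $H\in V$.

Moreover $V\ne0$. To see this, take $F\ne0$ with small support in the interior of $B$, and take $\tau$ supported in $B$ that displaces $\supp F$. The flow of $F-F\circ\tau^{-1}$ consists of the commutators $[\Tphi_F^t,\tau]$, and these have pseudonorm zero by Lemma~\ref{le:comm}.

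Choose a nonzero $H\in V$, and a Darboux ball on which $H=x_1+const$. Let $B'$ be a smaller concentric open ball. Then $\partial G/\partial y_1\in V$ for all $G\in C_c^\infty(B')$. Every unitary rotation of $B'$ extends to an element of $\Ham(M)$, so that all the first partial derivatives of such $G$ lie in $V$. By the compactly supported Poincar\'e lemma, $V$ contains every function in $C_c^\infty(B')$ with zero integral. The images of $B'$ under $\Ham(M)$ cover the connected manifold $M$, and so every function in $C_c^\infty(M)$ with zero integral is a finite sum of functions with zero integral, each supported in one of these images. Hence it lies in $V$.

Now fix $G\in C_c^\infty(M)$ with $0\le G\le1$ and $I:=\int G\,\om^n/n!>0$. If $\Tphi$ is autonomous, then (\ref{eq:V}) shows that
$$
d\bigl(\Tphi,\Tphi_G^{\,\Cal(\Tphi)/I}\bigr)=0.
$$
This identity passes to products, and then by (\ref{eq:lip}) to all $\Tphi$, since every Hamiltonian is a uniform limit of piecewise autonomous ones with support in a fixed compact set. Thus $\|\Tphi\|\le|\Cal(\Tphi)|/I$, and we may let $I\to\Vol(M)$. The opposite inequality holds because each $H_t$ vanishes somewhere, so that $\max|H_t|\le\max H_t-\min H_t$.
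\end{proof}

\section{The main argument}\label{s:main}

Here we prove Theorem~\ref{thm:main}(i) and Corollary~\ref{cor:sq}. The proof of Theorem~\ref{thm:main}(ii) is deferred to \S\ref{s:nondeg}.

\subsection{A criterion for finite diameter}

Suppose that $x,y,r:M\to\R$ are smooth functions, and put $\mu:=(x,r)$ and $\Om:=\mu(M)\subset\R^2$.

\begin{defn}\label{def:T}
We say that $(x,y,r)$ {\bf satisfies condition (T)} if\smallskip

\NI{\rm (a)} $\{x,r\}=0$, $\ dy(X_x)=1$ and $dy(X_r)=0$;\smallskip

\NI{\rm (b)} $\Om$ is locally compact and $(\mu,y):M\to\Om\times\R$ is proper.
\end{defn}

In this situation the flow of any function $f\circ\mu$, $f\in C^\infty(\R^2)$, preserves $\mu$ and changes $y$ at a constant rate along each orbit. By (b) it is complete. Moreover any two such flows commute.

\begin{prop}\label{prop:crit}
Suppose that condition {\rm (T)} holds. Suppose also that $\Om$ is covered by relatively open sets $\Om_1,\dots,\Om_m$ such that every compact subset of $U_i:=\mu^{-1}(\Om_i)$ has displacement energy at most $\kappa$ in $M$. Then:\smallskip

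\NI{\rm (i)} $e(K)\le4m\kappa$ for every compact $K\subset M$;\smallskip

\NI{\rm (ii)} for every symplectic manifold $N$, including a point, the group $\THam(M\times N)$ has diameter at most $16m\kappa$.
\end{prop}

\begin{proof}
The flow $\tau^t$ of $x$ preserves each $U_i$ and increases $y$ by $t$. If $K$ is compact and $L$ exceeds the oscillation of $y$ on $K$, then the sets $\tau^{jL}(K)$, $j\ge0$, are disjoint. Multiplying $Lx$ by a cutoff function that equals $1$ near $\bigcup_{0\le t\le\ell L}\tau^t(K)$, we see that each $U_i$ is roomy, and that $M\times N$ is roomy too. By Lemma~\ref{le:sik},
\begin{equation}\label{eq:Ui}
\|\Tpsi\|\le4\kappa\quad\mbox{ whenever $\Tpsi$ is supported in some $U_i$.}
\end{equation}

Now fix $K$ and $L$ as above. Choose smooth functions $\rho_i$ on $\R^2$ such that $\rho_i|_\Om$ has compact support in $\Om_i$ and $\sum\rho_i=1$ near $\mu(K)$. Let $\phi_i^t$ be the flow of
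$$
H_i:=L\,x\,\rho_i(x,r).
$$
These flows commute, and $\sum H_i=Lx$ near the invariant set $\mu^{-1}(\mu(K))$. Therefore $\phi^1_m\cdots\phi^1_1$ agrees with $\tau^L$ on $K$, and so displaces $K$.

It remains to make the supports compact. Put $K_1:=K$ and $K_{i+1}:=\phi_i^1(K_i)$. Multiply $H_i$ by a compactly supported function of $y$ that equals $1$ near $\bigcup_{0\le t\le1}\phi_i^t(K_i)$. By (b) the resulting function has compact support in $U_i$, and its time $1$ map $\psi_i$ agrees with $\phi_i^1$ on $K_i$. Thus $\psi_m\cdots\psi_1$ displaces $K$. By (\ref{eq:Ui}) it has pseudonorm at most $4m\kappa$. This proves (i).

It follows that compact subsets of $M\times N$ also have displacement energy at most $4m\kappa$. Hence (ii) holds by Lemma~\ref{le:sik}, applied with $U=M\times N$.
\end{proof}

\subsection{The staircase}\label{ss:stair}

Consider $\R^3\times\R/\Z$ with coordinates $(x,y,r,\theta)$ and form $dx\wedge dy+dr\wedge d\theta$, and let $E$ be its open subset
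$$
E:=\{r>x+1\}.
$$
For each $k\in\Z$ define the $k$th {\it step} to be
$$
M_k:=\bigl\{(x,y,w)\in\R^2\times\C\ :\ |x-k|<\tfrac14\bigr\},
$$
with the standard form. On $M_k$ put
$$
r:=k+\pi|w|^2,\qquad\theta:=\tfrac1{2\pi}\arg w.
$$
Where $w\ne0$, the form on $M_k$ is again $dx\wedge dy+dr\wedge d\theta$. Since $x+1>k$ on $M_k$, these coordinates give a symplectomorphism
$$
M_k\cap\{r>x+1\}\;\cong\;E\cap\{|x-k|<\tfrac14\}.
$$
We define $M$ by gluing all the $M_k$ to $E$ along these open sets.

The functions $x,y,r$ are smooth on $M$. The image $\Om$ of $\mu=(x,r)$ is the union of the relatively open, locally compact sets
$$
\{r>x+1\}\quad\mbox{ and }\quad\{|x-k|<\tfrac14,\ r\ge k\},\ \ k\in\Z,
$$
whose preimages are exactly $E$ and the $M_k$. In particular two points with the same value of $\mu$ lie in a common chart, so that $M$ is Hausdorff. On each chart the map $(\mu,y)$ is the quotient by the circle action generated by $r$. Hence it is proper. Since $X_x=\partial_y$ and $X_r=\partial_\theta$, condition (T) holds.

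The strip $\{|x-k|<\frac14\}$ has infinite area, and so each $M_k$ is symplectomorphic to $\R^4$. Also $M$ is simply connected, because the generator of $\pi_1(E)$ contracts in $M_k$.

\begin{lemma}\label{le:stair}
$M$ satisfies the hypotheses of Proposition~\ref{prop:crit} with $m=3$ and $\kappa=8$.
\end{lemma}

\begin{proof}
Let
$$
U_1:=\bigcup_k M_k\cap\{\pi|w|^2<4\},\qquad E_k:=E\cap\{k+2<r<k+4\}.
$$
Let $U_2$ be the union of the $E_k$ with $k$ even, and $U_3$ the union of those with $k$ odd. All three unions are disjoint unions, and each $U_i$ is the preimage of a relatively open subset of $\Om$. We have $U_2\cup U_3=E$. A point of $M_k\less E$ has $r\le x+1<k+4$, and so lies in $U_1$. Thus the $U_i$ cover $M$.

Choose a compactly supported $G:\C\to[0,8]$ whose time $1$ map displaces the disc $\{\pi|w|^2\le4\}$. A compact set $K\subset U_1$ meets only finitely many steps. On each of these consider the function $\chi_k(x,y)G(w)$, where $\chi_k$ is a cutoff function on the strip that equals $1$ near the projection of $K\cap M_k$. The steps are disjoint. Hence the sum of these functions takes values in $[0,8]$, and its time $1$ map displaces $K$. So $e(K)\le8$.

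Next let $K\subset E_k$ be compact. The function $(x-k)y$ generates the flow
\begin{equation}\label{eq:slide}
(x,y,r,\theta)\mapsto\bigl(k+e^{-t}(x-k),\,e^ty,\,r,\,\theta\bigr).
\end{equation}
On $E_k$ both $x$ and $k$ are less than $r-1$, so that for $t\ge0$ this flow maps $E_k$ into itself. For large $t$ it takes $K$ into
$$
E_k\cap\{|x-k|<\tfrac14\}\;\subset\;U_1.
$$
By cutting off the Hamiltonian, we obtain an element of $\Ham(E_k)$ that moves $K$ into $U_1$. This can be done simultaneously in finitely many $E_k$ of the same parity. Therefore each compact subset of $U_2$ or $U_3$ is Hamiltonian isotopic to a compact subset of $U_1$, and so has displacement energy at most $8$.
\end{proof}

Theorem~\ref{thm:main}(i) and Corollary~\ref{cor:sq}(i) now follow from Proposition~\ref{prop:crit}.

\begin{proof}[Proof of Corollary~\ref{cor:sq}(ii)]
We use the wrapping construction of \cite{LM1}. Let $B\subset M$ be a closed ball of capacity $\ell$, where $\ell$ is a positive integer. Because $M$ is roomy, there is $g\in\Ham(M)$ such that $B,g(B),\dots,g^\ell(B)$ are disjoint. Since $\|g\|\le384$, after reparametrizing time we may suppose that $g$ is generated by a Hamiltonian with $|H_t|\le400$ that vanishes for $t$ near $0$ and $1$. Extend $H$ periodically. Its flow then satisfies $\psi_{s+j}=\psi_sg^j$ for $j\in\Z$. Define
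$$
\Psi:B\times(0,\ell)\times(0,1)\to M\times\R/\Z\times(-400,401)
$$
by
$$
\Psi(p,s,u):=\bigl(\psi_s(p),\ s,\ u+H_s(\psi_s(p))\bigr).
$$
The map $(p,s)\mapsto\psi_s(p)$ pulls $\om$ back to $\om-ds\wedge d(H_s\circ\psi_s)$. Hence $\Psi$ preserves $\om+ds\wedge du$. It is injective, because $\psi_s(B)$ is disjoint from $\psi_{s+j}(B)=\psi_s(g^j(B))$ when $0<j<\ell$. Its domain contains an open $6$-ball of capacity $\ell$, and the annulus in its target embeds in $D(801)$.
\end{proof}

\section{Nondegeneracy}\label{s:nondeg}

Holomorphic curves of large area may escape from the staircase, but there is a fixed area below which they cannot. This is enough to prove Theorem~\ref{thm:main}(ii). McDuff uses a collar in the same way in \cite{Mcm} to deal with precompact open sets.

\begin{defn}\label{def:col}
We say that $M$ has a {\bf uniform collar} if it is an open subset of a symplectic manifold $X$ with a compatible almost complex structure $J$, and there are $\rho,\hbar>0$ such that, in the associated metric:\smallskip

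\NI{\rm (a)} closed balls of radius $3\rho$ with center in $M$ are compact;\smallskip

\NI{\rm (b)} if ${\rm dist}(p,M)\le2\rho$, then every nonconstant compact connected $J$-holomorphic curve through $p$ whose boundary (possibly empty) lies outside the open $\rho$-ball about $p$ has area at least $\hbar$.
\end{defn}

By the monotonicity lemma \cite[\S4.3]{Si2}, these conditions hold for small $\rho$ whenever the closed balls of some fixed radius centered in $M$ are compact and have uniformly bounded geometry. By this we mean uniform bounds on the curvature and on the derivatives of $J$, together with a uniform lower bound on the injectivity radius.

\begin{prop}\label{prop:col}
If $M$ has a uniform collar, then $e(L)>0$ for every closed connected Lagrangian submanifold $L\subset M$. Hence $\|\cdot\|$ is nondegenerate on $\Ham(M)$.
\end{prop}

\begin{proof}
The second claim follows from the first, because every $\phi\ne\id$ displaces a small Lagrangian torus. For geometrically bounded manifolds the first claim is due to Chekanov \cite{Ch1}, following Gromov \cite{Gr} and Polterovich \cite{P}. We recall Oh's version of the proof \cite{Oh}, and supply the $C^0$ bound that it needs.

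A $J$-holomorphic disc with boundary on $L$ and area less than $\hbar$ lies within distance $2\rho$ of $L$ by (b), and hence in a fixed compact set. Therefore there is $0<\hbar_L\le\hbar$ such that every nonconstant $J$-holomorphic disc with boundary on $L$ has area at least $\hbar_L$. We shall show that $e(L)\ge\hbar_L$. Suppose on the contrary that $L$ is displaced by a Hamiltonian $H$ with $\Ll(H)<\hbar_L$. Let $K\subset M$ be a compact set containing $L$ and the support of $H$.

Choose a smooth family of compactly supported functions $\beta_R:\R\to[0,1]$, $R\ge0$, that are nondecreasing for $s\le0$ and nonincreasing for $s\ge0$, with $\beta_0=0$ and with $\beta_R=1$ on $[-R,R]$ when $R\ge1$. Fix $q\in L$. Consider the space $\mathcal M$ of pairs $(R,u)$, where $u:\R\times[0,1]\to X$ is a finite energy solution of
$$
\partial_su+J\bigl(\partial_tu-\beta_R(s)X_{H_t}(u)\bigr)=0,\qquad u(s,0),\,u(s,1)\in L,\qquad u(0,0)=q,
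$$
whose extension to the closed disc represents $0\in\pi_2(X,L)$. (The extension exists by removal of singularities.) The usual energy identity gives
\begin{equation}\label{eq:en}
\iint|\partial_su|^2\,ds\,dt\;=\;\Bigl|\iint\beta_R'(s)H_t(u)\,ds\,dt\Bigr|\;\le\;\Ll(H)\;<\;\hbar_L.
\end{equation}

Each such $u$ stays within distance $2\rho$ of $K$. For otherwise it passes through a point $p$ at distance exactly $2\rho$ from $K$. The preimage of the closed $\rho$-ball about $p$ is then a compact subset of the interior of the strip, and $u$ is $J$-holomorphic near it. Enlarge this preimage slightly to a compact surface with boundary, and apply (b) to a component that meets $u^{-1}(p)$. This contradicts (\ref{eq:en}). Thus by (a) all the solutions lie in one compact subset of $X$.

Gromov compactness therefore applies. No sphere can bubble off, by (b) and (\ref{eq:en}), and no disc can bubble off, by the choice of $\hbar_L$. Further, $R$ is bounded on $\mathcal M$. If it were not, (\ref{eq:en}) would give a sequence of paths $u(s,\cdot)$ with $\int|\partial_tu-X_{H_t}|^2dt\to0$, and a subsequence would converge to a trajectory of $H$ from $L$ to $L$.

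Hence $\mathcal M$ is compact. It is the zero set of a Fredholm section of index $1$. Its part over $R=0$ consists of the constant map to $q$, which is a regular zero. A small perturbation of the section away from $R=0$ now gives a compact $1$-manifold with exactly one boundary point. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Define $X$ in the same way as $M$, but from the larger pieces
$$
\widehat E:=\{r>x+\tfrac12\},\qquad\widehat M_k:=\{|x-k|<\tfrac13\}\subset\R^2\times\C.
$$
On $\widehat E\cap\widehat M_k$ we have $\pi|w|^2=r-k>\frac16$. Thus the gluing makes sense, and $X$ is a symplectic manifold containing $M$. On $\widehat E$ define $J$ by $J\partial_x=\partial_y$ and $J\partial_r=\partial_\theta$. Extend it over each $\widehat M_k$ by using one fixed compatible complex structure on $\C$ that has this form where $\pi|w|^2\ge\frac16$.

The translations $y\mapsto y+1$ and $(x,r)\mapsto(x+1,r+1)$ generate an action of $\Z^2$ on $X$ that preserves $\om$, $J$ and $M$. If $\overline M$ is the closure of $M$ in $X$, then $\overline M\cap\{r\le x+2\}$ is compact modulo this action. On the other hand, the ball of radius $\frac12$ about a point with $r\ge x+2$ is a ball in the flat manifold $\R^3\times\R/\Z$. Therefore the closed balls of some fixed radius centered in $M$ are compact and have uniformly bounded geometry. The same is true for $M\times N\subset X\times N$ when $N$ is closed or Euclidean. Now apply Proposition~\ref{prop:col}.
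\end{proof}

\section{Examples}\label{s:ex}

We now prove Proposition~\ref{prop:two} and Theorem~\ref{thm:vol}.

\subsection{Two spheres}

Let $S_-$ and $S_+$ be spheres of area $6$, with action--angle coordinates $(r,\theta)$ normalized so that $r\in[-4,2]$ on $S_-$ and $r\in[-2,4]$ on $S_+$. Both contain the annulus $A:=\{|r|<\frac32\}$. The point is that their equators $\{r=-1\}$ and $\{r=1\}$ are different circles in $A$.

\begin{proof}[Proof of Proposition~\ref{prop:two}]
Let $M'$ be obtained from
$$
M_-:=(-3,-1)\times\R\times S_-,\qquad E':=(-3,3)\times\R\times A,\qquad M_+:=(1,3)\times\R\times S_+
$$
by identifying points with the same coordinates $(x,y,r,\theta)$. As in \S\ref{ss:stair}, this is a symplectic manifold on which condition (T) holds. It is homotopy equivalent to the union of two spheres along a circle, and so to a wedge of three spheres.

Cover $M'$ by the six open sets
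$$
\begin{array}{lll}
M_-\cap\{r<-1\},\quad&M_-\cap\{r>-1\},\quad&E'\cap\{r>-1\},\\[2pt]
M_+\cap\{r>1\},&M_+\cap\{r<1\},&E'\cap\{r<1\}.
\end{array}
$$
Each set in the first two columns is the product of a strip with an open hemisphere. An open hemisphere is displaced by a half turn of the sphere, which is generated by a function with values in $[0,3]$. Hence the compact subsets of these four sets have displacement energy at most $3$. A cutoff of the flow (\ref{eq:slide}), with $k=-2$ for the first row and $k=2$ for the second, moves any compact subset of a set in the third column into the set to its left. Therefore Proposition~\ref{prop:crit} applies with $m=6$ and $\kappa=3$, and the diameter is at most $288$.

Define $X$ in the same way from the intervals $(-4,-\frac12)$, $(-4,4)$, $(\frac12,4)$ and the annulus $\{|r|<2\}$. The closure of $M'$ in $X$ is compact modulo translations in $y$. Hence any translation invariant $J$ gives a uniform collar, and Proposition~\ref{prop:col} applies.
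\end{proof}

\subsection{Finite volume}\label{ss:vol}

To keep the volume finite we send only a thin part of the support of a Hamiltonian to each step. The rest will be cheap to displace where it stands.

Let $D:=\{|z|<1\}$ and $F:=\{|w|<4\}$ be discs in two copies of $\C$, and let $P:=[0,1]^2\subset F$. For $j\ge2$ let $\Gamma_j$ be the ladder formed by $\partial P$ and the horizontal segments that divide $P$ into $j$ equal rectangles. Let $N_j\subset\{|w|<2\}$ be the interior of a smooth regular neighborhood of $\Gamma_j$ with area $a_j<2^{-j}$. Its closure is a disc with $j$ holes. By Moser's theorem for surfaces with boundary \cite{Ba}, there is an area preserving embedding
$$
\iota_j:N_j\to D(2a_j)\subset W_j:=D(100\,a_j).
$$
This embedding shrinks the holes.

Choose disjoint open sectors $A_j\subset\C$ with vertex $0$, whose radii are such that $Q_j:=A_j\cap\{|z|>2\}$ has area $2$. Define $Y$ by gluing the sets $Q_j\times W_j$ to
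$$
Y_0:=(D\times F)\cup\bigcup_j(A_j\times N_j)\;\subset\;\C^2
$$
along $Q_j\times N_j$, by means of $\id\times\iota_j$. The function $z$ is continuous on $Y$. Two points with the same value of $z$ both lie in $Q_j\times W_j$ if $z\in Q_j$, and otherwise both lie in $Y_0$. Thus $Y$ is Hausdorff. It is a connected symplectic manifold of finite volume.

\begin{lemma}\label{le:Y}
There is a compact set $B\subset Y$ with nonempty interior such that $e(B)=0$. This remains true if a compact subset of $D\times\{3<|w|<4\}$ is removed from $Y$.
\end{lemma}

\begin{proof}
Let $K\subset D$ be a closed disc of area $1$. Choose a function $f_0$ on $D$ whose time $1$ map displaces a closed disc $K'$, and a Hamiltonian $g_t$ on $D$ whose time $1$ map $\tau$ displaces $\supp f_0$, both with support in $K$. Then the time $1$ map of $f:=f_0-f_0\circ\tau^{-1}$ also displaces $K'$. We claim that
\begin{equation}\label{eq:fh}
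\|\Tphi_{fh}\|\le4\,e(K\times\supp h)\quad\mbox{ for all }\ h\in C_c^\infty(F).
\end{equation}
Indeed, suppose that $\psi$ displaces $K\times\supp h$. Choose $\beta\in C_c^\infty(F)$ that equals $1$ on an open neighborhood $O$ of $\supp h$, and is such that $\psi$ still displaces $K\times\supp\beta$. The time $1$ map of $g_t\beta$ restricts to $\tau\times\id$ on $D\times O$. Hence it carries the function $f_0h$ to $(f_0\circ\tau^{-1})h$. These two functions have disjoint supports, so that $\Tphi_{fh}=[\Tphi_{f_0h},\Tphi_{g\beta}]$. Now (\ref{eq:fh}) follows from Lemma~\ref{le:comm}.

Fix $j$, and choose $h_0\in C_c^\infty(N_j)$ that equals $1$ near $\Gamma_j$. Let $h_1$ equal $1-h_0$ on the odd numbered rectangles of $P$ and vanish elsewhere, and define $h_2$ similarly from the even ones. These three functions are smooth and Poisson commute, and their sum is $1$ on $P$. Therefore the functions $fh_i$ commute, and the product of their time $1$ maps equals $\phi_f^1\times\id$ on $D\times{\rm Int}\,P$. This product displaces $B:=K'\times P'$, where $P'$ is a fixed closed disc in ${\rm Int}\,P$. By (\ref{eq:fh}),
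$$
e(B)\le4\sum_{i=0}^2e(K\times\supp h_i).
$$

For $i=1,2$ the set $\supp h_i$ is displaced by vertical translation through $1/j$. This is generated by a cutoff of ${\rm Re}\,w/j$ with support in $\{|w|<3\}$. Hence $e(K\times\supp h_i)\le6/j$.

For $i=0$, observe that $D\cup A_j$ is an open topological disc and that $Q_j$ is a subdisc of area greater than that of $K$. Hence there is a compactly supported Hamiltonian on $D\cup A_j$ that moves $K$ to a disc $K''\subset Q_j$. Multiply it by a function in $C_c^\infty(N_j)$ that equals $1$ near $\supp h_0$. The resulting isotopy of $Y$ moves $K\times\supp h_0$ to
$$
K''\times\iota_j(\supp h_0)\;\subset\;K''\times D(2a_j)\;\subset\;Q_j\times W_j.
$$
There it can be displaced in the $W_j$ direction with energy at most $4a_j$.

Thus $e(B)\le16a_j+48/j$ for every $j$, and so $e(B)=0$. The whole argument applies to the open subset of $Y$ obtained by replacing $F$ with $\{|w|<3\}$, which proves the last statement.
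\end{proof}

Next we need loops with nonzero Calabi invariant. Their existence was first noticed by McDuff \cite{Mcs}; the following example is convenient here.

\begin{lemma}\label{le:loop}
Let $X_a$ be the product of two spheres of areas $a$ and $1$. There is a Hamiltonian that generates a loop on $X_a$, vanishes near a point $p$, and has total integral $a(a-1)/2$.
\end{lemma}

\begin{proof}
Let $r_1\in[0,a]$ and $r_2\in[0,1]$ be the moment maps of the rotations of the two spheres, and let $p$ be the point where both vanish. Then $H:=r_1-r_2$ generates a loop $\gamma_t$, and $\int H\om^2/2=a(a-1)/2$. In a Darboux ball about $p$ this is a loop in the simply connected group $SU(2)$. Choose a homotopy $A_{s,t}$ of based loops in $SU(2)$ from $A_{0,t}=\id$ to $A_{1,t}=\gamma_t$.

Take the quadratic Hamiltonian that generates $s\mapsto A_{s,t}$, and multiply it by a cutoff function on the ball that equals $1$ near $p$. Call the result $K_{s,t}$, and let $s\mapsto\eta_{s,t}$ be its flow. Since $K_{s,0}=K_{s,1}=0$, the paths $t\mapsto\eta_{s,t}$ are based loops. They agree with $A_{s,t}$ near $p$. Their Hamiltonians $G_{s,t}$, normalized to have support in the ball, satisfy
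$$
\partial_sG-\partial_tK=\pm\{G,K\},\qquad G_{0,t}=0.
$$
Since $K$ and $dK$ vanish at $p$, we find that $G_{s,t}(p)=0$. Integrating the same identity shows that $\int_0^1\!\int G_{s,t}\,\om^2dt=0$.

The loop $\eta_{1,t}^{-1}\gamma_t$ is generated by $(H-G_{1,t})\circ\eta_{1,t}$. Near $p$ the loop is the identity, so that this function is constant there. The constant is zero because $H(p)=G_{1,t}(p)=0$. Its total integral is that of $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vol}]
Two connected symplectic $4$-manifolds can be joined by a tube as follows. Choose a Darboux chart in each, write its coordinates as $(s,v)\in\R\times\R^3$, and for small $\delta$ remove the closed box $[0,\delta]\times[-\delta,\delta]^3$ from each chart. Now take the open box $(-\delta,2\delta)\times(-\delta,\delta)^3$. Glue its part $\{s<0\}$ to the first chart and its part $\{s>\delta\}$ to the second, in both cases by the identity. The result is Hausdorff, because the points at which the glued parts could accumulate along $s=0$ or $s=\delta$ have been removed from the charts. It is a connected noncompact symplectic manifold.

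Let $Z$ be obtained by joining both $X_2$ and $X_{\sqrt2}$ to $Y$ in this way. In $Y$ use two disjoint charts inside $D\times\{3<|w|<4\}$. In $X_a$ use a chart on which the Hamiltonian of Lemma~\ref{le:loop} vanishes. Then $Z$ has finite volume, and $e(B)=0$ in $Z$ by Lemma~\ref{le:Y}. Hence Proposition~\ref{prop:null} gives the stated formula for the pseudonorm on $\THam(Z)$.

The two Hamiltonians of Lemma~\ref{le:loop} extend by zero to compactly supported Hamiltonians on $Z$. They generate loops with Calabi invariants $1$ and $1-1/\sqrt2$, and these numbers generate a dense subgroup of $\R$. Therefore every $\phi\in\Ham(Z)$ has lifts with arbitrarily small Calabi invariant, so that $\|\phi\|=0$.
\end{proof}

\end{document}
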